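\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\numberwithin{equation}{section}

\def\aa{{\mathbb A}}
\def\TT{{\mathbb T}}
\def\bc{\backslash}
\def\m{{\mathfrak m}}
\def\oo{{\mathfrak o}}
\def\BB{{\mathfrak B}}
\def\O{{\mathcal O}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\cW{{\mathcal W}}
\def\LL{{\bf L}}
\def\RR{{\bf R}}
\def\hG{\widehat G}
\def\rb{\bar\rho}
\def\Bun{{\rm Bun}}
\def\Div{{\rm Div}}
\def\Fl{{\rm Fl}}
\def\Gr{{\rm Gr}}
\def\Wh{{\rm Wh}}
\def\Av{{\rm Av}}
\def\Eig{{\rm Eig}}
\def\Ext{{\rm Ext}}
\def\Hom{{\rm Hom}}
\def\End{{\rm End}}
\def\Fr{{\rm Frob}}
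\def\tr{{\rm tr}}

\begin{document}
\title[Integral Jacquet-Langlands]
{Integral Jacquet-Langlands correspondence for inner forms of $GL_n$ in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} Let $B$ be a central simple algebra of dimension $n^2$ over a global field of characteristic $p$, and let $\ell\neq p$. We consider automorphic forms on $B^\times$ with $\ell$-adic integral or torsion coefficients, localized at an absolutely irreducible mod $\ell$ Galois representation. We prove that they form a tensor product, over the Hecke algebra of $GL_n$, of local factors, and that the factor at $v$ depends only on $B_v$ and on the local Galois representation. There is no condition on $n$, on $\ell\neq p$, on the Hasse invariants or on the ramification. We deduce Ihara's lemma for all inner forms of $GL_n$, and a product formula for multiplicities modulo $\ell$.

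\tableofcontents

\section{Introduction}

This paper establishes a global Jacquet-Langlands correspondence with integral and torsion coefficients, for every inner form $B^\times$ of $GL_n$ over a global field $F$ of characteristic $p$. Let $\m$ be the maximal ideal of the Hecke algebra attached to an absolutely irreducible mod $\ell$ Galois representation. Let $\TT$ be the Hecke algebra {\it of $GL_n$} localized at $\m$, and $\rho$ the Galois representation with values in $\TT$. The main result is an isomorphism
$$\cA(B)_\m\simeq\bigotimes_v\Pi_{B_v}(\rho|_{W_{F_v}}),$$
where $\cA(B)$ is the space of automorphic forms on $B^\times$, the tensor product is over $\TT$, and $\Pi_{B_v}$ is a purely local construction which commutes with every change of coefficients. Ihara's lemma for $B^\times$ follows, and so does the locality of multiplicities modulo $\ell$.

With complex coefficients the correspondence is due to Jacquet and Langlands for $n=2$ (\cite{JL}), to Badulescu and Renard over number fields (\cite{Ba}, \cite{BRe}), and to Badulescu and Roche for division algebras over function fields (\cite{BR}). These proofs compare traces, and traces do not see lattices. The naive integral statement is in fact false: Ribet found multiplicity two modulo $\ell$ for quaternion algebras over $\mathbb Q$ (\cite{Ri}). For $n=2$ over number fields, and under various hypotheses, Helm (\cite{He}) and Manning (\cite{Ma}) showed that this failure is governed by local modules at the ramified places.

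A factorization of the above kind was proved by Emerton for $GL_2$ over $\mathbb Q$ (\cite{Em}), and the local families for the split group $GL_n$ were introduced by Emerton and Helm (\cite{EH}). For inner forms it is predicted by the conjectures of Zhu (\cite{Zh}) and of Scholze and Li-Huerta (\cite{LH}, Conjecture F), which are formulated through the categorical local Langlands conjecture. The work of Hansen and Mann on the latter (\cite{HM}) has coefficients in $\overline{\mathbb Q}_\ell$; we use no form of that conjecture. Ihara's lemma in higher rank was conjectured for unitary groups by Clozel, Harris and Taylor (\cite{CHT}); see \cite{Bo} and \cite{Ya} for results in that setting. For $GL_n$ over $F$ it follows from the Fourier expansion, which a division algebra does not have. To our knowledge neither the factorization nor Ihara's lemma is in the literature for general $B$ and $n>2$.

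The proof gives a substitute for the missing Fourier expansion. By \cite{LH}, the forms on $GL_n$ and the forms on $B^\times$ are two stalks of one sheaf, which lives on a product of stacks of vector bundles on Fargues-Fontaine curves. We recover the second stalk from the Whittaker coefficients of this sheaf. The method is that of Drinfeld and Laumon (\cite{Lau}, \cite{FGV2}), whose transposition to these curves was begun by Ansch\"utz and Le Bras (\cite{ALB}). The difficulty is that $\rho$ may be reducible at every place, so that the sheaf is not cuspidal and its expansion has degenerate terms. We remove them by an averaging at one auxiliary point, and show that the averaging does not change the highest cohomology of the stalk. The kernel we use is the Iwahori-Whittaker sheaf of \cite{AB} and \cite{BGMRR}. The idea that such a sheaf controls Whittaker coefficients comes from the geometric Langlands program (\cite{Ra}, \cite{FR}).

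The second section is local: it constructs $\Pi_B(\rho)$ and proves the reconstruction theorem. The third section states the correspondence. The fourth proves it, using results of V. Lafforgue, Xue and Li-Huerta on shtukas. The fifth gives three consequences, among them the compatibility with \cite{BR}. We do not compute the local factors explicitly, and we say nothing about residually reducible global representations.

\section{Local}

\subsection{Basic facts}\label{basic}

Fix $n\geq2$ and a prime $\ell\neq p$. Let $\oo$ be the ring of integers of a finite extension of ${\mathbb Q}_\ell$ containing $\sqrt p$ and the $p$-th roots of unity, with uniformizer $\varpi$ and residue field $k$. A {\bf coefficient ring} is a local $\oo$-algebra of finite cardinality with residue field $k$. We fix one, $A$. We write $N\subset GL_n$ for the upper unitriangular group and $\hG$ for the dual group $GL_n$ over $A$. Representations of $\hG$ are finite free over $A$.

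Let $E$ be a local field of characteristic $p$. Fix a non trivial character $\psi:E\to\oo^\times$ and a complete algebraically closed extension $C$ of $E$. Stacks are v-stacks over $C$, and $D(-)$ is the derived category of \'etale sheaves of $A$-modules, with the operations of \cite{Sc} and \cite{GHW}. A {\bf geometric point} is a space $S={\rm Spa}(C',C'^+)$ over $C$ with $C'$ algebraically closed. For a stack over $S$, $R\Gamma_c$ denotes the direct image with proper support to $S$. We often describe such direct images by their stalks, as base change allows.

We use the notation and results of \cite{FS}. Thus $X_S$ is the Fargues-Fontaine curve, $\Bun$ the stack of vector bundles of rank $n$, and $\Div$ the space of divisors of degree one, which we call points. The space $\Div$ is proper over $C$, and a smooth representation of the Weil group $W_E$ defines a sheaf on it. The inclusion $E\subset C$ gives a point $x$; we fix a local parameter $t$ at $x$. The completed local ring is $C[[t]]$, so the Grassmannian $\Gr$ at $x$ is the analytification of the usual affine Grassmannian. We write $|\nu|$ for the dimension of the Schubert cell $\Gr^\nu$. The $N((t))$-orbit $\Gr_N$ of the origin satisfies (\cite{MV})
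\begin{equation}\label{mv}
\dim(\Gr_N\cap\Gr^\nu)\leq|\nu|/2.
\end{equation}

Let $\Ext(Q,L)$ be the stack of extensions of a vector bundle $Q$ by a line bundle $L$. An extension of $L$ by itself is the same as an $E$-torsor $\tau$, and gives a local system $\psi(\tau)$ of rank one. Given a point with local parameter $t$, let $\tau(a)$ be the torsor obtained from the trivial extension $\O f_1\oplus\O f_2$ by replacing $f_2$ with $f_2+at^{-1}f_1$ in the lattice at that point. It is additive in $a$. Put $\cL(a)=\psi(\tau(a))$, a local system on $\aa^1$.

\begin{lemme}\label{tools}
{\rm (a)} Let $f$ be a torsor under $H^0(Q)$, where $Q$ has positive slopes. Then $f$ is cohomologically smooth and $f_!(f^*(-)\otimes f^!A)={\rm id}$.

{\rm (b)} We have $R\Gamma_c(\aa^1,\cL)=0$. More generally, if a vector group acts on a stack over $S$, and a complex $\cK$ is equivariant against $\cL\circ l$ for a non zero linear form $l$, then $R\Gamma_c(\cK)=0$.

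{\rm (c)} Let $Q,L$ be defined over a geometric point $S$, and let $\cK\in D(\Ext(Q,L))$. Assume that for every $\sigma:L\to Q$, defined over any geometric point above $S$, the complex
$$\widehat\cK(\sigma)=R\Gamma_c\big(\Ext(Q,L),\ \cK(\xi)\otimes\psi(\sigma^*\xi)\big)$$
lies in $D^{\leq0}$. Then $\cK\in D^{\leq c}$, where $c$ depends only on the Harder-Narasimhan polygon of $Q\otimes L^{-1}$.
\end{lemme}

{\bf Proof.} (a) follows from \cite{FS}, II.3.5 and V.2.1.

(b) If $y$ is the point, the total space of $\tau$ is the open disc $H^0(\O(y))$. Translations by $E$ act trivially on its cohomology, so the $\psi$-part vanishes. For the second claim, compute $R\Gamma_c$ of the pullback of $\cK$ by the action map. It is a shift of $R\Gamma_c(\cK)$, and it is zero by the K\"unneth formula.

(c) Split $Q\otimes L^{-1}$ according to the sign of the slopes. The negative part has no sections. It contributes to $\Ext(Q,L)$ the classifying stack of a group as in (a), which does not change the category of sheaves. For slopes $\geq0$, the Fourier inversion theorem of \cite{ALB} says that $\cK$ is, up to an invertible complex, the transform of $\widehat\cK$ with respect to $\psi^{-1}$. This is a direct image with proper support along a finite dimensional space.\qed
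\ \\

We will need the results of this section for a finite product $E=\prod E_v$ of local fields, with a common $C$. Then $X_S$ is the disjoint union of the curves, $x$ has one point on each of them, and degrees are tuples. Each stack below is the product of the stacks attached to the factors, and each kernel is the external product. The proofs apply word for word, so we write them with one factor.

\subsection{Whittaker coefficients}

Let $\cN$ be the stack of pairs $(\cE,s)$ with $\cE\in\Bun$ and $s\in H^0(\cE)$. Let $\cN^d$ be the part where $\deg\cE=d$, and $\kappa:\cN\to\Bun$ the projection. For a finite set $I$, let $\cN_I$ be the stack over $\Div^I$ obtained by allowing $s$ to have poles at the given points. It contains $\cN\times\Div^I$ as a closed substack, with inclusion $\iota$. A representation $V$ of $\hG^I$ has a Satake sheaf $\cS_V$ (\cite{FS}, VI) and acts on $D(\cN_I)$ by
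$$(T_V\cC)(\cE,s)=R\Gamma\big(\{\hbox{modifications $\cE'$ of $\cE$}\},\ \cS_V\otimes\cC(\cE',s)\big).$$
As on $\Bun$, this action is exact and monoidal in $V$, and compatible with fusion and base change. It commutes with $\kappa^*$. We normalize it so that $\wedge^j$ corresponds to the modifications $\cE\subset\cE'\subset\cE(y)$ of length $j$.

Fix a geometric point $S$ and a finite set $\Sigma$ of points of $X_S$, and let $\cN_\Sigma$ be the corresponding fiber. For a tuple $\lambda=(\lambda_1,\dots,\lambda_n)$ of divisors supported on $\Sigma$, let $\Fl_\lambda$ be the stack of bundles with a complete flag and isomorphisms $\cE_i/\cE_{i-1}\simeq\O(\lambda_i)$. The meromorphic section $1$ of $\O(\lambda_1)$ maps $\Fl_\lambda$ to $\cN_\Sigma$. We say $\lambda$ is {\bf dominant} if $\lambda_1\leq\dots\leq\lambda_n$. In this case the pullback of $\cE_{i+1}/\cE_{i-1}$ along $\O(\lambda_i)\subset\O(\lambda_{i+1})$ is an $E$-torsor $\tau_i$, and we set
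$$\Wh_\lambda(\cC)=R\Gamma_c\big(\Fl_\lambda,\ \cC\otimes\psi({\textstyle\sum}\tau_i)\big)\Big[\sum_{i<j}\deg(\lambda_j-\lambda_i)\Big].$$
The next lemma is the geometric form of Shintani's recursion; compare \cite{NP}.

\begin{lemme}\label{pieri}
{\rm (a)} Stratify the stack which computes $\Wh_\lambda(T_V\cC)$ by the type $\lambda'$ of the flag induced on $\cE'$. The strata with $\lambda'$ not dominant contribute zero.

{\rm (b)} If $V$ is $\wedge^j$ placed at $y\in\Sigma$, then $\Wh_\lambda(T_V\cC)$ is a successive extension of the $\Wh_{\lambda+\epsilon y}(\cC)$, where $\epsilon\in\{0,1\}^n$ has sum $j$ and $\lambda+\epsilon y$ is dominant.
\end{lemme}

{\bf Proof.} (a) Project the stratum to $\Fl_{\lambda'}$ and fix $\cE'$. Suppose $\lambda'_i(y)>\lambda'_{i+1}(y)$. Write the lattice of $\cE'$ at $y$ as $\bigoplus_j t^{-\lambda'_j(y)}\O f_j$, where $f_j$ lifts the section $1$ of the $j$-th graded piece. The automorphisms $f_{i+1}\mapsto f_{i+1}+at^{-1}f_i$ preserve this flagged lattice. So they act on the fiber, by moving $\cE$, and they preserve $\cS_V$. They add $\tau(a)$ to $\tau_i(\cE)$ and do not change the other torsors. Apply Lemma \ref{tools} (b).

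(b) Here $\lambda'=\lambda+\epsilon y$. If it is dominant, then $\tau_i(\cE)=\tau_i(\cE')$ for all $i$. Indeed, according to the value of $(\epsilon_i,\epsilon_{i+1})$, the two subquotients of rank two are equal, or differ by a twist, a pullback or a pushout. The stratum is a bundle of affine spaces over $\Fl_{\lambda'}$, of dimension $a'=\#\{i<i':\epsilon_i>\epsilon_{i'}\}$. Put $a=\#\{i<i':\epsilon_i<\epsilon_{i'}\}$. The sheaf $\cS_V$ is constant with shift $a+a'$, so the total shift is $a-a'$. This is the difference between the shifts in $\Wh_{\lambda'}$ and $\Wh_\lambda$.\qed
\ \\

The stack $\Fl_0$ is $[S/N(E)]$. It maps to the open substack $[*/P(E)]\subset\cN^0$ where $\cE$ is trivial and $s\neq0$; here $P$ is the stabilizer of a vector. So $\Wh_0$ is restriction to this substack followed by the exact functor
$$\Wh(\pi)=(\pi\otimes\psi)_{N(E)}.$$
Let $\cG_0$ be the extension by zero of the compact induction of $\psi^{-1}$ from $N(E)$ to $P(E)$. By the theory of Bernstein and Zelevinsky (\cite{BZ}, 3.2; \cite{EH}, 3.1 for our coefficients), $M\mapsto\cG_0\boxtimes M$ is left adjoint to $\Wh_0$ and the unit is an isomorphism. The functors, the unit and the counit are given by kernels, so this remains true after taking the product with any stack.

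\begin{prop}\label{cs}
Let $\cK\in D(\cN^0_S)$, and let $V$ be a tensor product of exterior powers and their duals, placed at points of $\Sigma$. Let $V_0$ be the dual of $\Hom_{\hG^\Sigma}(V,A)$. The map $V\to V_0$ induces an isomorphism
$$\Wh_0(T_V\iota_*\cK)\simeq V_0\otimes\Wh_0(\cK).$$
\end{prop}

{\bf Proof.} If $\lambda$ is dominant and $\iota_*\cK$ is not zero on $\Fl_\lambda$, then $\lambda_1\geq0$ and $\sum\deg\lambda_i=0$, so $\lambda=0$. Write the dual of $\wedge^j$ as $\wedge^{n-j}\otimes\det^{-1}$; the last factor acts by a twist. By Lemma \ref{pieri} (b), the left side is a successive extension of $m$ copies of $\Wh_0(\cK)$. By Pieri's rule, $m$ is the multiplicity of the trivial Weyl character in the character of $V$. As $V$ is tilting, $V_0$ is free of rank $m$ and $V\to V_0$ is surjective (\cite{Ja}, II.4.13 and II.E).

In particular the claim holds if $\Wh_0(\cK)=0$. So we may replace $\cK$ by $\cG_0\boxtimes\Wh_0(\cK)$, and then by $\cG_0$. Both sides are now free of rank $m$ in degree $0$, and it is enough to prove surjectivity. This follows if $\Wh_0(T_{V'}\iota_*\cG_0)\in D^{\leq0}$, where $V'$ is the kernel of $V\to V_0$. By Lemma \ref{pieri} (a) only the stratum $\lambda'=0$ contributes. Its fibers over $\Fl_{\lambda'}=[S/N(E)]$ are products of copies of $\Gr_N$. On $\Gr^\nu$ a Satake sheaf lies in degrees $\leq-|\nu|$, so the bound follows from (\ref{mv}).\qed

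\subsection{Schur sheaves}

Fix $d>0$. For $\mu=(\mu_1,\dots,\mu_r)$ with $1\leq\mu_i\leq n$ and $\sum\mu_i=d$, put $V_\mu=\boxtimes_i\wedge^{\mu_i}$ and $Y_\mu=\Div^r$. Let $Y=\coprod_\mu Y_\mu$, and let ${\rm pr}:\cN^d\times Y\to\cN^d$ be the projection. Define
$$\LL:D(\cN^d)\to D(Y),\qquad \LL\cC|_{Y_\mu}=\Wh_0\,\iota^*T_{V_\mu}\iota_*{\rm pr}^*\cC.$$
A geometric point $y$ of $Y_\mu$ whose coordinates lie in $\Sigma$ makes $V_\mu$ a representation $V_y$ of $\hG^\Sigma$.

A {\bf diagonal} is a map $\alpha:\Div^I\to Y_\mu$ given by a surjection $\{1,\dots,r\}\to I$. It makes $V_\mu$ a representation $V_\alpha$ of $\hG^I$. A {\bf Schur sheaf} is a sheaf $M$ on $Y$ with maps $f_*:\alpha^*M\to\beta^*M$, for all diagonals $\alpha,\beta$ with the same source and all $f\in\Hom_{\hG^I}(V_\alpha,V_\beta)$. These maps must be linear in $f$ and compatible with identities, composition and surjections $I\to I'$. They give maps $f_*:M_y\to M_z$ for all equivariant $f:V_y\to V_z$. By fusion, $\LL\cC$ is a Schur sheaf whenever it is concentrated in degree $0$.

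\begin{lemme}\label{comonad}
The functor $\LL$ has a right adjoint $\RR$, and for $M\in D(Y)$
$$(\LL\RR M)_y\simeq\prod_z\Hom_A\big(\Hom_{\hG^\Sigma}(V_y,V_z),M_z\big).$$
Here $z$ runs over the finitely many points of $Y$ which define the same divisor $\sum\mu_iy_i$ as $y$. The component at $f$ is $f_*$ followed by the counit.
\end{lemme}

{\bf Proof.} The functor $\Wh_0:D(\cN^0\times Y)\to D(Y)$ preserves colimits and has a fully faithful left adjoint. So it has a fully faithful right adjoint. Let $\cK$ be the image of $M$ by the latter; thus $\Wh_0\cK=M$. The complex $T_{V_\mu^\vee}\iota_*\cK$ is supported where $s$ has no poles, hence
$$\RR M={\rm pr}_*\iota^*T_{V_\mu^\vee}\iota_*\cK.$$
As $Y$ is proper, $(\LL\RR M)_y$ is the direct image of a complex on $Y_S$ whose stalk at $z$ is $\Wh_0(T_{V_y\otimes V_z^\vee}\iota_*\cK_z)$. By Proposition \ref{cs} this stalk is $\Hom_{\hG^\Sigma}(V_y,V_z)^\vee\otimes M_z$. Central characters show that it vanishes unless $y$ and $z$ define the same divisor. So the complex is supported on finitely many disjoint sections, and the formula follows. The last assertion holds because the counit is induced by the evaluation $V_z\otimes V_z^\vee\to A$.\qed

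\begin{prop}\label{realize}
There is a functor $M\mapsto\cC(M)$ from Schur sheaves to $D(\cN^d)$ such that:

{\rm (a)} $\LL\cC(M)\simeq M$ as Schur sheaves;

{\rm (b)} if $\LL\cC$ is concentrated in degree $0$, there is a map $\cC\to\cC(\LL\cC)$, natural in $\cC$, whose cone is killed by $\LL$.
\end{prop}

{\bf Proof.} By Lemma \ref{comonad} the comonad $\LL\RR$ is $t$-exact. So its comodules which are concentrated in degree $0$ form an ordinary category, with no higher coherence data.

Let $M$ be a Schur sheaf. Each triple $(\alpha,\beta,f)$ gives a map $\LL\RR M\to\alpha_*\beta^*M$, namely $f_*$ followed by the counit. By the lemma, these maps together embed $\LL\RR M$ in the product of their targets. The structure maps $M\to\alpha_*\beta^*M$ factor through this subsheaf, because on stalks they come from $m\mapsto(f\mapsto f_*m)$. We get a map $M\to\LL\RR M$. It is a coaction: on stalks the axioms say that ${\rm id}_*={\rm id}$ and $(gf)_*=g_*f_*$. When $M=\LL\cC$ it is the canonical coaction, by the triangle identity. A map of sheaves respects the coactions if and only if it commutes with the $f_*$.

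Let $\cC(M)$ be the totalization of the cobar complex $\RR(\LL\RR)^\bullet M$. The functor $\LL$ has finite amplitude, so the terms lie in $D^{\geq-c}$ for one $c$. The fiber of the map from $\cC(M)$ to the $m$-th partial totalization then lies in $D^{\geq m-c}$. Hence $\LL$ commutes with this totalization. After applying $\LL$ the cobar complex is a split resolution of $M$, which gives (a). In (b) we take the coaugmentation of $\RR(\LL\RR)^\bullet\LL\cC$.\qed

\subsection{Averaging at the point $x$}

Let $\cE''$ be a bundle with a basis $e=(e_1,\dots,e_n)$ of its fiber at $x$. Lift $e$ to a basis of the completion. Let $\Omega=\Omega(\cE'',e)$ be the space of modifications $\cE'\supset\cE''$ at $x$ whose lattice is
$$u\cdot\bigoplus_it^{1-i}\O e_i\quad\hbox{with }u\in N[[t]],\qquad\hbox{and put}\quad\chi(\cE')=\sum_iu_{i,i+1}\bmod t.$$
This is an orbit of the group of matrices which lie in $N$ modulo $t$, and $\chi$ comes from a character of that group which is trivial on matrices congruent to $1$. So $\Omega$ and $\chi$ do not depend on the lift. Replacing $e$ by $eu$, with $u\in N$, preserves $\Omega$ and subtracts $\sum u_{i,i+1}$ from $\chi$. For $\cC\in D(\cN^d)$ we define, on the stack of triples $(\cE'',e,s)$ with $s\in H^0(\cE'')$ and $s(x)=e_1$, the complex
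$$\Av(\cC)(\cE'',e,s)=R\Gamma_c\big(\Omega,\ \cC(\cE',s)\otimes\cL(\chi)\big).$$

Now let $B$ be a central simple $E$-algebra of dimension $n^2$. There is a unique semistable bundle $b$ of rank $n$ with $\End(b)\simeq B$ whose degree $d$ satisfies $n^2<d\leq n^2+n$. We use this $d$ from now on. Let $i_b:[*/B^\times]\to\Bun$ be the corresponding open substack. Complexes on it are complexes of smooth representations of $B^\times$.

Consider a bundle $\cE$ in this substack, with a basis $f$ of $\cE$ modulo $t^{2n}$. Let $\cE''\subset\cE$ be the modification spanned at $x$ by the $e_i=t^{i-1}f_i$. Since $\cE''(-x)\supset\cE(-nx)$ and $d>n^2$, the bundle $\cE''(-x)$ has positive slopes. So the sections $s$ of $\cE''$ with $s(x)=e_1$ form a torsor under $H^0(\cE''(-x))$. Let $\phi$ be the smooth projection from the stack of triples $(\cE,f,s)$ to $[*/B^\times]$, and set
$$\Phi(\cC)=\phi_!\big(\Av(\cC)\otimes\phi^!A\big).$$

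\begin{prop}\label{fourier}
There is a constant $c$ such that $\LL\cC\in D^{\leq0}$ implies $\Phi(\cC)\in D^{\leq c}$. In particular $\LL\cC=0$ implies $\Phi(\cC)=0$.
\end{prop}

{\bf Proof.} Assume $\LL\cC\in D^{\leq0}$. In this proof ``bounded'' means bounded above by a constant independent of $\cC$ and of the geometric point.

Let $\lambda$ be dominant and effective, of total degree $d$. At each point of its support it gives a partition. Take $y\in Y$ given by the columns of these partitions. By Lemma \ref{pieri} (b), $(\LL\cC)_y$ is a successive extension of one copy of $\Wh_\lambda(\cC)$ and of some $\Wh_{\lambda'}(\cC)$ with $\lambda'$ smaller in the dominance order. By induction, all the $\Wh_\lambda(\cC)$ are bounded.

It is enough to bound the stalks of $\Av(\cC)$ at the triples used in $\Phi$. For $0\leq r<n$, a {\bf datum of length $r$} over a geometric point consists of:

- divisors $0=\lambda_0\leq\lambda_1\leq\dots\leq\lambda_r$ disjoint from $x$; we put $L_i=\O(\lambda_i-(i-1)x)$, with generator $t^{i-1}$ at $x$;

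- a bundle $Q$ of rank $n-r$ with a basis $e_{r+1},\dots,e_n$ at $x$;

- a map $\sigma:L_r(-x)\to Q$ with $\sigma(x)=e_{r+1}$.

Let $\cM$ be the stack of bundles $\cE''$ with a flag whose successive quotients are identified with $L_1,\dots,L_r,Q$, and with a basis $e$ at $x$ which is adapted to the flag and lifts the given bases. For $1\leq i\leq r$, the extension $\cE''/\cE''_{i-1}$ of $\cE''/\cE''_i$ by $L_i$ is split at $x$ by $e$. So it comes from an extension by $L_i(-x)$. Pull the latter back along $L_i(-x)\subset L_{i+1}$ if $i<r$, and along $\sigma$ if $i=r$. We get an $E$-torsor $\tau''_i$. Let $s$ be the section $1$ of $L_1$, or $\sigma$ if $r=0$, and put
$$\Xi=R\Gamma_c\big(\cM,\ \Av(\cC)\otimes\psi({\textstyle\sum_{i\leq r}}\tau''_i)\big).$$
For $r=0$ this is a stalk of $\Av(\cC)$. We bound $\Xi$ by descending induction on $r$.

Let $r=n-1$. Then $\sigma$ identifies $Q$ with a line bundle $L_n$, where $\lambda_n\geq\lambda_{n-1}$. Each $\cE'\in\Omega$ inherits a flag of type $\lambda$. The map $(\cE'',e,\cE')\mapsto\cE'\in\Fl_\lambda$ is a composite of bundles of affine spaces: $\cE''$ runs over an orbit of the unipotent automorphisms of the flagged lattice of $\cE'$, and $e$ over an $N$-torsor. Choose a lift of $e$ adapted to the flag. After a twist by $\O(ix)$, the extension defining $\tau''_i$ has lattice $\langle t^{1-i}e_i,\,t^{-i}e_{i+1}\rangle$ at $x$. The one defining $\tau_i(\cE')$ has lattice $\langle t^{1-i}e_i,\,t^{-i}(e_{i+1}+u_{i,i+1}e_i)\rangle$. Hence
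$$\sum\tau_i(\cE')=\sum\tau''_i+\tau(\chi(\cE')),$$
and $\Xi$ is a bounded shift of $\Wh_\lambda(\cC)$.

Let $r<n-1$. Since $\sigma(x)\neq0$, the saturation of the image of $\sigma$ is a line bundle $L_{r+1}$, with $\lambda_{r+1}\geq\lambda_r$ disjoint from $x$. Put $Q'=Q/L_{r+1}$, with basis $e_{r+2},\dots,e_n$. The stack $\Ext(Q',L_{r+1}(-x))$ classifies extensions of $Q'$ by $L_{r+1}$ with a lift of this basis. So it carries a family of data of length $r$ which contains ours, and $\Xi$ is a stalk of a complex $\cK$ on it.

For $\sigma':L_{r+1}(-x)\to Q'$, the transform $\widehat\cK(\sigma')$ is given by the formula for $\Xi$ in length $r+1$, except that $\sigma'(x)$ is arbitrary. The vector group of substitutions
$$e_j\mapsto e_j+u_je_{r+1}\qquad(j>r+1)$$
acts on the stack in that formula. It multiplies $\Av(\cC)$ by $\cL(-u_{r+2})$, adds $\tau(\langle u,\sigma'(x)\rangle)$ to $\tau''_{r+1}$, and does not change the other torsors. By Lemma \ref{tools} (b), $\widehat\cK(\sigma')=0$ unless $\sigma'(x)=e_{r+2}$. In particular the degenerate term $\sigma'=0$ vanishes. If $\sigma'(x)=e_{r+2}$, we have a datum of length $r+1$ and $\widehat\cK(\sigma')$ is bounded. Lemma \ref{tools} (c) now bounds $\cK$.

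The constants are uniform. Indeed, the bundles $Q'$ which occur are quotients of the initial $\cE''$, so they have positive slopes, and $\deg L_i\geq-n$. So only finitely many degrees and polygons occur.\qed

\begin{prop}\label{stalk}
Let $\cF\in D(\Bun)$. For a representation $V$ of $\hG$ over $k$ which is trivial on the center, put $K_V=i_b^*T_V(\cF\otimes^L_Ak)$, the Hecke operator being taken at $x$.

{\rm (a)} If all $K_V$ lie in $D^{\leq0}$, then $\Phi(\kappa^*\cF)\in D^{\leq0}$ and $H^0\Phi(\kappa^*\cF)\simeq H^0(i_b^*\cF)$, naturally in $\cF$.

{\rm (b)} If all $K_V$ vanish, so does $\Phi(\kappa^*\cF)$.
\end{prop}

{\bf Proof.} The complex $\Av(\kappa^*\cF)$ does not depend on $s$, so Lemma \ref{tools} (a) removes this variable. Let $H=GL_n(C[t]/t^{2n})$, seen as an algebraic group, and $g=\dim H$. We get $\Phi(\kappa^*\cF)=i_b^*T_\Theta\cF$, where the kernel $\Theta$ is the direct image with proper support of $\cL(\chi)[2g]$ under the action map $H\times\Omega\to\Gr$. In the basis $f$, the space $\Omega$ lies in $\Gr_N$ and $\chi$ is the sum of the residues of the entries just above the diagonal.

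The fiber over the origin is $H$. So the stalk of $\Theta$ there is perfect, lies in $D^{\leq0}$, and has $H^0=A$. This gives a map from $\Theta$ to the unit kernel. Let $\Theta'$ be its fiber.

Let $\nu\neq0$. The function $\chi$ does not vanish identically on any component of $\Gr_N\cap\Gr^\nu$ of dimension $|\nu|/2$. Indeed, this is a statement about varieties over $\overline{\mathbb F}_p$. Such a component would give a non zero class in $H^0_c(\Gr_N,{\rm IC}_\nu\otimes\chi^*{\rm AS})$, where ${\rm AS}$ is an Artin-Schreier $\overline{\mathbb Q}_\ell$-sheaf. That group is zero by the geometric Casselman-Shalika formula (\cite{FGV1}, \cite{NP}).

The fiber of $H\times\Omega$ over a point of $\Gr^\nu$ has relative dimension $g-|\nu|$ over $\Omega\cap\Gr^\nu$. The matrices ${\rm diag}(c^{n-1},\dots,c,1)$ define an action of ${\mathbb G}_m$ on this fiber which multiplies $\chi$ by $c$. So in the fiber we have $\{\chi\neq0\}={\mathbb G}_m\times\{\chi=1\}$. By (\ref{mv}) and the previous paragraph, both $\{\chi=0\}$ and $\{\chi=1\}$ have dimension at most $g-|\nu|/2-1$. As $R\Gamma_c({\mathbb G}_m,\cL)=A[-1]$, the stalk of $\Theta$ on $\Gr^\nu$ is perfect and lies in degrees $\leq-|\nu|-1$.

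Thus $\Theta'\otimes^L_Ak$ lies in perverse degrees $\leq-1$. By the Satake equivalence it is a finite extension of sheaves $\cS_V[j]$, with $j\geq1$ and $V$ as in the statement. Moreover any complex $K$ over $A$ is a finite extension of copies of $K\otimes^L_Ak$. So in case (a) we have $i_b^*\cF\in D^{\leq0}$ and $i_b^*T_{\Theta'}\cF\in D^{\leq-1}$, and in case (b) both vanish.\qed

\subsection{Transfer of Galois representations}

Let $\rho:W_E\to GL_n(A)$ be a smooth representation. Evaluating representations of $\hG$ and their morphisms on $\rho$ gives a Schur sheaf $M_\rho$, with $M_\rho|_{Y_\mu}=\boxtimes_i\wedge^{\mu_i}\rho$. The complex
$${\bf P}_B(\rho)=\Phi(\cC(M_\rho))$$
is bounded above by Proposition \ref{fourier}. We define the {\bf local factor} $\Pi_B(\rho)$ to be its highest non zero cohomology group, or $0$ if the complex is zero. It is a smooth $A[B^\times]$-module. The choices of \ref{basic} are made once for each local field.

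\begin{theo}\label{local}
{\rm (a)} For every map $A\to A'$ of coefficient rings, $\Pi_B(\rho)\otimes_AA'\simeq\Pi_B(\rho\otimes_AA')$. The module $\Pi_B(\rho)$ does not change when $C$ is enlarged.

{\rm (b)} Let $E=\prod E_v$ and $B=\prod B_v$. Let $\Lambda\to A$ be a map of coefficient rings, and let $\rho_v:W_{E_v}\to GL_n(A)$ be smooth. Let $\cF$ be a complex of $\Lambda$-modules on $\Bun$ such that:

{\rm (i)} $\LL\kappa^*\cF$ is concentrated in degree $0$, and is isomorphic as a Schur sheaf to the external product over $A$ of the $M_{\rho_v}$;

{\rm (ii)} all $K_V$ lie in $D^{\leq0}$, and they all vanish if $H^0(i_b^*\cF)=0$.

Then
$$H^0(i_b^*\cF)\simeq\bigotimes_v\Pi_{B_v}(\rho_v)\qquad\hbox{(tensor product over $A$).}$$
If an endomorphism of $\cF$ acts in {\rm (i)} by an element of $A$, it acts here by the same element.
\end{theo}

{\bf Proof.} By Propositions \ref{realize} (b) and \ref{fourier}, when $\LL\cC$ is concentrated in degree $0$ there is a natural isomorphism
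\begin{equation}\label{unique}
\Phi(\cC)\simeq\Phi(\cC(\LL\cC)).
\end{equation}
The functors $\LL$ and $\Phi$ are made of pullbacks, tensor products and direct images with proper support. So they commute with extension and restriction of scalars, with external products and with extension of $C$.

(a) As $M_\rho$ is flat, (\ref{unique}) applies to $\cC(M_\rho)\otimes^L_AA'$ and gives ${\bf P}_B(\rho)\otimes^L_AA'\simeq{\bf P}_B(\rho\otimes A')$. The maximal ideal of $A$ is nilpotent, so a non zero module stays non zero after tensoring with $A'$. The claim follows by right exactness. The argument for $C$ is the same.

(b) Apply (\ref{unique}), over $\Lambda$, to $\kappa^*\cF$ and to the external product over $A$ of the $\cC(M_{\rho_v})$. By (i), $\Phi(\kappa^*\cF)$ is the derived tensor product over $A$ of the ${\bf P}_{B_v}(\rho_v)$, compatibly with endomorphisms. If one factor is zero, both sides of the claim vanish by Proposition \ref{stalk} (a). Otherwise the highest cohomology group of $\Phi(\kappa^*\cF)$ is $\bigotimes_v\Pi_{B_v}(\rho_v)$, which is not zero. Then $H^0(i_b^*\cF)\neq0$, by (ii) and Proposition \ref{stalk} (b). By Proposition \ref{stalk} (a), this is the highest cohomology group.\qed

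\section{Main result}

\subsection{Basic facts}

Let $F$ be a global field with field of constants ${\mathbb F}_q$ and ring of adeles $\aa$. Let $Z$ be a finite non empty set of places, and $U$ the complementary affine curve. Let $B$ be a central simple $F$-algebra of dimension $n^2$ which splits outside $Z$. We put $G=GL_n$, $G'=B^\times$ and $G'_Z=\prod_{v\in Z}B_v^\times$. We identify $G'$ and $G$ outside $Z$, and put $K^Z=\prod_{u\notin Z}GL_n(O_u)$. As in \cite{BR}, we divide by $J=a^{\mathbb Z}$, where $a$ is an idele of non zero degree with $a_v=1$ for $v\in Z$.

Let $\cH$ be the Hecke algebra of $K^Z$ over $\oo$, and $T_{u,j}\in\cH$ the element with Satake transform $\tr\wedge^j$ at $u$. Let
$$\rb:\pi_1(U)\to GL_n(k)$$
be continuous and absolutely irreducible. Let $\m$ be the kernel of the map $\cH\to k$ which sends $T_{u,j}$ to $\tr\wedge^j\rb(\Fr_u)$.

\subsection{Automorphic forms}

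Let $\Lambda=\oo/\varpi^i$ with $i\geq1$. We put
$$\cA(B,\Lambda)=C_c^\infty\big(G'(F)\bc G'(\aa)/JK^Z,\Lambda\big).$$
It is a smooth $\cH[G'_Z]$-module. Let $\TT$ be the image of $\cH_\m$ in the endomorphisms of $\cA(M_n(F),\Lambda)_\m$.

Let $\Eig(B)$ be the contragredient of $\cA(B,k)/\m$. Since $\ell\neq p$, integration identifies it with the space of all $k$-valued functions on the adelic quotient which are fixed by an open subgroup and have the Hecke eigenvalues of $\rb^\vee$.

\subsection{Claim of the correspondence}

For a global representation $\rho$ we write $\rho_v$ for its restriction to $W_{F_v}$.

\begin{theo}\label{main} {\bf Integral Jacquet-Langlands correspondence.}

{\rm (a)} If $\TT=0$, then $\cA(B,\Lambda)_\m=0$ for every $B$. Otherwise $\TT$ is a coefficient ring, and $\rb$ has a lift $\rho:\pi_1(U)\to GL_n(\TT)$ with $\tr\wedge^j\rho(\Fr_u)=T_{u,j}$.

{\rm (b)} In the second case there is, for every $B$, an isomorphism of $\cH[G'_Z]$-modules
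$$\cA(B,\Lambda)_\m\simeq\bigotimes_{v\in Z}\Pi_{B_v}(\rho_v),$$
the tensor product being taken over $\TT$.
\end{theo}

\begin{theo}\label{modl} {\bf Eigenspaces modulo $\ell$ and Ihara's lemma.}

Assume that $\m$ occurs for some inner form of $GL_n$ split outside $Z$. Then for every $B$:

{\rm (a)} $\Eig(B)$ is admissible and isomorphic to $\bigotimes_{v\in Z}\Pi_{B_v}(\rb_v)^\vee$.

{\rm (b)} If $B$ splits at $v\in Z$, every irreducible $GL_n(F_v)$-subrepresentation of $\Eig(B)$ is generic. All of them are isomorphic, and their class depends only on $\rb_v$.
\end{theo}

As $Z$ may be enlarged, (b) applies to every place where $B$ splits.

\section{The proof}

\subsection{Cohomology of shtukas}

Let $W$ be the Weil group of $U$ and $W_0$ its geometric part. Let $V$ be a representation of $\hG^I$ over $\Lambda$ on which the diagonal center acts trivially. Let $H^j_I(V)$ be the compactly supported cohomology of the stack of $G'$-shtukas modulo $J$, with coefficients in $\cS_V$, in the limit over the levels supported on $Z$. We use the following properties, due to V. Lafforgue and Xue (\cite{La}, \cite{Xu1}, \cite{Xu2}; see also \cite{EX} and \cite{Fe} for torsion coefficients). When $B$ is not split we need them only for $\Lambda=k$.

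- $H^j_I(V)$ is functorial in $V$ and compatible with fusion. It has commuting actions of $W^I$, $\cH$ and $G'_Z$, and $W_0^I$ acts smoothly. For $V=1$ it is $\cA(B,\Lambda)$ if $j=0$, and zero otherwise.

- Let $\hG$ act on $\hG^m$ by conjugation. A tuple in $W^m$ and a $\hG$-map $V\to V'\otimes\O(\hG^m)$ define an excursion operator $H^j(V)\to H^j(V')$. These operators are compatible with composition and with maps of free groups over $W$. The action of $W^I$ is the case of the coaction $V\to V\otimes\O(\hG^I)$. In particular the ring $\BB=\varinjlim\O(\hG^m)^{\hG}$ acts, the colimit being over free groups of finite rank mapping to $W$.

- Let $c_j(\gamma)\in\BB$ be given by $\tr\wedge^j$ and $\gamma\in W$. Then $T_{u,j}$ acts as $c_j(\Fr_u)$.

Other conventions for the Satake isomorphism would replace $\rb$ by its dual throughout. We view $\BB$ as an $\cH$-algebra. Let $R$ be the profinite universal deformation ring of $\rb$ over $\Lambda$, and $\rho_R$ the universal deformation. The next proposition is a torsion form of the argument of Drinfeld, Lafforgue and Zhu (\cite{LZ}).

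\begin{prop}\label{morita}
The localization $\cA(B,\Lambda)_\m$ is a discrete $R$-module, and $Rh=\cH h$ is finite for each of its elements $h$. We have $H^j_I(V)_\m=0$ for $j\neq0$, and
$$H^0_I(V)_\m\simeq V(\rho_R)\otimes_R\cA(B,\Lambda)_\m,$$
compatibly with all the actions, with morphisms in $V$ and with fusion.
\end{prop}

{\bf Proof.} Let $h\in H^j_I(V)$ and $\BB_h=\BB/{\rm Ann}(h)$. By smoothness, the functions $\gamma\mapsto c_i(\gamma)h$ are right invariant under an open subgroup of $W_0$. They are class functions, so this subgroup may be taken normal in $W$, and then inside $\ker\rb$. The quotient $\Gamma$ of $W$ is an extension of $\mathbb Z$ by a finite group. The $c_i(\gamma)$ generate $\BB$ (\cite{Do}). Choosing $m$ generators of $\Gamma$, we see that $\BB_h$ is a quotient of $\O(\hG^m)^{\hG}$. So it is finitely generated, and its closed points give semisimple representations of $\Gamma$ over $\bar k$.

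Choose $\gamma_1,\dots,\gamma_{n^2}\in W$ whose images under $\rb$ are a basis of $M_n(k)$, and put
$$\delta=\det\big(c_1(\gamma_i\gamma_{i'})\big)_{i,i'}\in\BB.$$
After multiplying by an element of $\ker\rb$, we may take the $\gamma_i$ of large degree. By Chebotarev's theorem, each $\gamma_i\gamma_{i'}$ is then a Frobenius element in $\Gamma$. So $\delta$ coincides in $\BB_h$ with an element of $\cH\setminus\m$.

The closed points of $\BB_h[1/\delta]$ give irreducible representations. As $J$ acts trivially, their determinant is trivial on a fixed element of non zero degree. A central element of infinite order of $\Gamma$ therefore acts in them by a root of unity of bounded order. So they are finite in number, and $\BB_h[1/\delta]$ is finite. Hence $(\BB_h)_\m$ is finite. By the theorems of Chebotarev and Brauer-Nesbitt, its only possible closed point is $\rb$. If it is not zero, it is therefore a coefficient ring, and its $c_i(\gamma)$ come from a unique deformation of $\rb$ (\cite{Ch}, Theorem 2.22). It is a quotient of $R$, and of $\cH$ by Chebotarev's theorem. This proves the first claim, for all the $H^j_I(V)_\m$.

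Now fix one $\delta$ as above; it acts invertibly on all these modules. The locus $\delta\neq0$ of $\hG^{n^2}$ consists of bases of $M_n$, and is a $PGL_n$-torsor over its affine quotient. So the equivariant bundle defined by $V$ is there a direct summand of a trivial one. This means that there are $\hG$-maps $\alpha_i:V\to\O(\hG^{n^2})$ and $\beta_i:1\to V\otimes\O(\hG^{n^2})$ such that $\sum\beta_i\alpha_i$ is a power $\delta^e$.

Put ${\mathcal V}=\varinjlim(V\otimes\O(\hG^m))^{\hG}$. The excursion operators give a map
$${\mathcal V}\otimes_\BB H^j(1)_\m\to H^j_I(V)_\m,$$
and $h\mapsto\delta^{-e}\sum\beta_i\otimes\alpha_i(h)$ is its inverse. The same formula shows that evaluation at $\rho_R$ is an isomorphism ${\mathcal V}\otimes_\BB R\simeq V(\rho_R)$. Both maps have the stated compatibilities.\qed

\subsection{The Whittaker module of $GL_n$}

\begin{lemme}\label{cusp}
The elements of $\Eig(B)$ are cuspidal, and $\Eig(B)$ is admissible.
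\end{lemme}

{\bf Proof.} Cuspidal functions of a given level are supported in a fixed set which is compact modulo the center (\cite{Ha}; \cite{MW}, I.2.9). The proof only needs $p$ to be invertible in the coefficients. So the first claim implies the second.

Suppose an element of $\Eig(B)$ has a non zero constant term along a proper parabolic subgroup, and take this subgroup minimal. We get a non zero cuspidal function on its Levi subgroup $M=\prod B_i^\times$. It is an eigenvector for $\cH$, acting through the Satake map. At each $u\notin Z$ the Hecke algebra of $M$ is finite over that of $G$. So, over $\bar k$, we find such a function which is an eigenvector for $M$ at one place $u$. The cuspidal functions with this level and these eigenvalues at $u$ form a finite dimensional space. So we find one which is an eigenvector for $M$ at all places outside $Z$.

On each $B_i^\times$ it gives a non zero eigenfunction $h$, compactly supported modulo a suitable group $J$. By the first paragraph of the previous proof, a closed point of $\BB_h$ gives a Galois representation with the eigenvalues of $h$. The sum of these representations has the Frobenius polynomials of $\rb^\vee$. This contradicts irreducibility.\qed
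\ \\

Write $\Wh_v$ for the functor $\Wh$ at $v$, and $\Wh_Z$ for their composite. Their ranks do not depend on the generic character.

\begin{prop}\label{whit}
Let ${\mathcal U}=\Eig(M_n(F))$.

{\rm (a)} For $v\in Z$, $\Wh_v$ is not zero on any non zero $GL_n(F_v)$-stable subspace of $\mathcal U$. Moreover $\dim\Wh_Z({\mathcal U})\leq1$.

{\rm (b)} The $R$-module $\cW=\Wh_Z(\cA(M_n(F),\Lambda)_\m)$ is cyclic and finite.
\end{prop}

{\bf Proof.} (a) Let $P'$ be the mirabolic subgroup with last row $(0,\dots,0,1)$. By Lemma \ref{cusp}, every $f\in{\mathcal U}$ has the Fourier expansion
$$f(g)=\sum_{\gamma\in N(F)\bc P'(F)}W_f(\gamma g).$$
So $W_f\neq0$ if $f\neq0$, which gives the first claim. By Shintani's recursion, $W_f$ is determined by the function $g_Z\mapsto W_f(g_Zg_0)$, separately for each $g_Z\in G_Z$; here $g_0\in G(\aa^Z)$ is a fixed element which accounts for the conductor of the additive character. If this function vanishes on $P'_Z$, then $f$ vanishes on $P'_ZG(\aa^Z)$, and $f=0$ by weak approximation. Hence $\mathcal U$ embeds in the smooth induction of a generic character from $N_Z$ to $P'_Z$. The latter has a one dimensional $\Wh_Z$ (\cite{BZ}, 3.2).

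(b) For an admissible representation, $\dim\Wh_Z$ is the number of generic constituents over $\bar k$, and this is the same for the contragredient (\cite{Vi}, III.1). So $\dim\cW/\m\cW\leq1$ by (a).

The module $\cA(M_n(F),\Lambda)_\m$ is the direct sum of its components of given depth, and each is generated by its vectors fixed under one open pro-$p$ subgroup (\cite{Da}, appendix). These fixed vectors form a finitely generated $\cH_\m$-module by Xue's finiteness theorem (\cite{Xu1}). By Proposition \ref{morita} it is finite. So each component is killed by a power of $\m$, and Nakayama's lemma applies to its image under $\Wh_Z$. At most one of these images is non zero, and it is cyclic. It is finite by Proposition \ref{morita}.\qed

\subsection{Comparison with $G'(\aa)$}

Following \cite{LH}, let $\Bun_{G',U}$ be the stack of $G'$-bundles on $U_S^{\rm an}$ with an isomorphism to their pullback by the Frobenius of $S$. Restriction to the places of $Z$ gives a map
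$${\rm loc}:\Bun_{G',U}/J\to\prod_{v\in Z}\Bun_{G',F_v}.$$
Put $\cF_{G'}={\rm loc}_!\Lambda$. Let $i_1$ be the inclusion of the locus where all the local bundles are trivial.

\begin{theo}\label{lh} {\rm (Li-Huerta, \cite{LH}, Theorems D and E)}
Let $I=\coprod_{v\in Z}I_v$ and $V=\boxtimes_{i\in I}V_i$, and let $T_V$ act with the legs $I_v$ on the factor at $v$. There is a natural isomorphism
$$H^j(i_1^*T_V\cF_{G'})\simeq H^j_I(V)$$
of representations of $G'_Z\times\prod_vW_{F_v}^{I_v}$.
\end{theo}

Here the left side, a sheaf on the space of legs, is the sheaf attached to a representation of the Weil groups by \cite{FS}, IX.2. With torsion coefficients the isomorphism is base change in the cartesian square of \cite{LH}, Theorem D, the Satake sheaves being pulled back from the local Hecke stacks. So it holds over $\Lambda$, and it is compatible with morphisms in $V$ and with fusion. Frobenius-stable modifications at places of $U$ act on that square by finite \'etale correspondences which commute with ${\rm loc}$. They give the action of $J$, and an action of $\cH$ on $\cF_{G'}$ for which the isomorphism is equivariant.

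We take $E=\prod_{v\in Z}F_v$ in Section 2, and view $\cF_G$ as a complex on $\Bun$.

\begin{lemme}\label{twist}
There is a semistable bundle $b'=(b'_v)$ with $\End(b'_v)\simeq B_v$ and $\sum_v\deg b'_v=0$, such that $i_{b'}^*T_V\cF_G\simeq i_1^*T_V\cF_{G'}$ for all $V$, compatibly with $\cH$.
\end{lemme}

{\bf Proof.} Let $\mathcal B$ be a maximal order of $B$ over $U$, and $\bar U=U\otimes\overline{\mathbb F}_q$. By Tsen's theorem, ${\mathcal B}_{\bar U}$ is the algebra of endomorphisms of a bundle $\cE_0$. The Frobenius pullback of $\cE_0$ is a twist of $\cE_0$ by a line bundle. As $Z$ is not empty, ${\rm Pic}(\bar U)$ is a quotient of the Jacobian, so $\Fr^*-1$ is surjective on it by Lang's theorem. After twisting $\cE_0$, we get a $\mathcal B$-linear isomorphism $\varphi:\cE_0\simeq\Fr^*\cE_0$.

Let $b'$ be the image of $(\cE_0,\varphi)$ under ${\rm loc}$. The bundle of endomorphisms of $b'_v$ is $B_v\otimes\O$, so $b'_v$ is semistable. Extend $\cE_0$ to the projective curve. The divisor of $\det\varphi$ has degree zero and lies above $Z$, so $\sum\deg b'_v=0$. The Morita equivalence $\cE\mapsto{\mathcal Hom}(\cE_0,\cE)$ identifies the global and local stacks for $G$ with those for $G'$. It sends $b'$ to the trivial bundle, and commutes with ${\rm loc}$ and with all modifications.\qed

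\subsection{End of the proof}

Let $\cF_\m$ be the colimit of $\cF_G\to\cF_G\to\cdots$, where the maps run through the countable image of $\cH\setminus\m$ in $\cH\otimes\Lambda$, each infinitely often. The functors we use commute with colimits, so this operation localizes their cohomology at $\m$. Each element of $\cH$ induces an endomorphism of $\cF_\m$.

Let $b$ be the bundle attached to $\prod B_v$ in Section 2. Then $b_v=b'_v(m_vx_v)$ for some integers $m_v$. Define
$$\cF(\cE)=\cF_\m\big(\cE(-{\textstyle\sum}m_vx_v)\big).$$
This is the Hecke translate of $\cF_\m$ by $\boxtimes_v\det^{-m_v}$ at the fixed point $x$. We check the hypotheses of Theorem \ref{local} (b).

By Lemma \ref{twist} and Theorem \ref{lh}, $i_b^*\cF=\cA(B,\Lambda)_\m$, and $K_V$ is the localized cohomology of $G'$-shtukas with coefficients in $k$. So (ii) follows from Proposition \ref{morita} for $B$ over $k$.

By Proposition \ref{whit} (b), $\cW\simeq A$ for a finite quotient $A$ of $R$, which is also a quotient of $\cH$. Let $\rho$ be the image of $\rho_R$ in $GL_n(A)$. The restriction of $\LL\kappa^*\cF$ to $Y_\mu$ is
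$$\Wh_Z\big(i_1^*T_V\cF_\m\big),\qquad V=V_\mu\boxtimes\big(\boxtimes_v{\det}^{-m_v}\big),$$
with the last legs fixed at $x$. The diagonal center acts trivially on $V$, because $\sum\deg b'_v=0$. By Theorem \ref{lh} and Proposition \ref{morita} for $GL_n$, this complex is $V(\rho_R)\otimes_R\cW$, in degree $0$. The fixed legs contribute a constant free module of rank one, independent of $\mu$. The identification respects morphisms and fusion. So $\LL\kappa^*\cF$ is, as a Schur sheaf, the external product over $A$ of the $M_{\rho_v}$, and $\cH$ acts through $A$. This is (i).

If $A=0$, Propositions \ref{fourier} and \ref{stalk} (a) give $\cA(B,\Lambda)_\m=0$ for every $B$. Otherwise Theorem \ref{local} (b) gives an isomorphism of $\cH[G'_Z]$-modules between $\cA(B,\Lambda)_\m$ and the tensor product over $A$ of the $\Pi_{B_v}(\rho_v)$. For $B=M_n(F)$ it shows that $\TT$ is a quotient of $A$. As $A$ acts faithfully on $\cW$, we have $\TT=A$. This proves Theorem \ref{main}.

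Under the hypothesis of Theorem \ref{modl} we have $\TT\neq0$. By Theorem \ref{local} (a), $\cA(B,k)/\m\simeq\bigotimes\Pi_{B_v}(\rb_v)$. This is admissible by Lemma \ref{cusp}. If it is not zero, each factor is admissible, and (a) follows by taking contragredients. If it is zero, so is one of the factors, and (a) is clear.

Finally let $\sigma_v=\Pi_{M_n(F_v)}(\rb_v)^\vee$. By (a), $\bigotimes\sigma_v=\Eig(M_n(F))$, which is not zero. By Proposition \ref{whit} (a), $\Wh_v(\sigma_v)$ is one dimensional, and $\Wh_v$ does not vanish on any non zero subrepresentation of $\sigma_v$. So $\sigma_v$ has a unique irreducible subrepresentation, and it is generic. If $B$ splits at $v$, then $\Eig(B)$ is, by (a), a direct sum of copies of $\sigma_v$. This proves (b).\qed

\section{Three consequences}

We assume $\TT\neq0$.\\

{\bf 1.} {\it Multiplicities and levels are local.} Let $K=\prod_{v\in Z}K_v$ be any compact open subgroup of $G'_Z$, and $\tau=\boxtimes\tau_v$ a smooth finite dimensional representation of $K$ over $k$. Theorem \ref{modl} (a) gives
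$$\Hom_K(\tau,\Eig(B))\simeq\bigotimes_{v\in Z}\Hom_{K_v}\big(\tau_v,\Pi_{B_v}(\rb_v)^\vee\big).$$
This replaces, modulo $\ell$, the multiplicity one theorem of \cite{BR}: every multiplicity is a product of local ones, with no global factor. In particular $\rb$ occurs on $B^\times$ with a given level and type if and only if a condition holds at each $v$, and this condition involves only $B_v$, $K_v$, $\tau_v$ and $\rb_v$.\\

{\bf 2.} {\it From $GL_n$ to $B^\times$.} For $B=M_n(F)$, Theorem \ref{main} gives $\bigotimes_v\Wh_v\Pi_{M_n(F_v)}(\rho_v)\simeq\cW\simeq\TT$. So each factor is invertible, hence free of rank one. Let $Z'$ be the set of places where $B$ does not split. We get
$$\cA(B,\Lambda)_\m\simeq\Wh_{Z'}\big(\cA(M_n(F),\Lambda)_\m\big)\otimes_\TT\bigotimes_{v\in Z'}\Pi_{B_v}(\rho_v).$$
There are also relations in which no local factor appears. Let $B_1$ and $B_2$ be ramified at disjoint subsets of $Z$, and let $B_3$ be the algebra of dimension $n^2$ in the Brauer class of $B_1\otimes B_2$. Rearranging the factors gives
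$$\cA(B_1,\Lambda)_\m\otimes_\TT\cA(B_2,\Lambda)_\m\simeq\cA(B_3,\Lambda)_\m\otimes_\TT\cA(M_n(F),\Lambda)_\m.$$
\ \\

{\bf 3.} {\it Coefficients in $\oo$, and the classical correspondence.} Write $\TT_i$ and $\rho_i$ for the objects attached to $\oo/\varpi^i$. The formation of $\cW$ commutes with reduction, so $\TT_i=\TT_{i+1}/\varpi^i$. Hence $\TT_\infty=\varprojlim\TT_i$ is finite over $\oo$. Assume $\cA(B,k)_\m\neq0$. For $K_v$ open and pro-$p$, the modules $\Pi_{B_v}(\rho_{i,v})^{K_v}$ are finite, by Theorem \ref{modl} (a) and Nakayama's lemma. Using Theorem \ref{local} (a), put
$$\Pi_v=\bigcup_{K_v}\varprojlim_i\Pi_{B_v}(\rho_{i,v})^{K_v}.$$
For each $i$, the isomorphisms of Theorem \ref{main} (b) form a non empty profinite set. By compactness they can be chosen compatible with reduction. So the tensor product of the $\Pi_v$ over $\TT_\infty$ is $\cA(B,\oo)_\m$, completed $\varpi$-adically at each level.

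Now let $B$ be a division algebra. The adelic quotient is compact, so no completion is needed. Identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$, respecting $\sqrt p$. Let $\pi$ be a cuspidal representation of $GL_n(\aa)/J$, unramified outside $Z$, whose Hecke eigenvalues lift $\m$. Assume it is $B$-compatible in the sense of \cite{BR}. By the two main theorems of \cite{BR}, the part of the semisimple module $\cA(B,\overline{\mathbb Q}_\ell)$ with these eigenvalues is one copy of $\bigotimes_{v\in Z}{\bf LJ}_v(\pi_v)$, where ${\bf LJ}_v$ is the local correspondence. So the eigenvalues define a map $\TT_\infty\to\overline{\mathbb Q}_\ell$, and comparing the factors gives
$$\Pi_v\otimes_{\TT_\infty}\overline{\mathbb Q}_\ell\simeq{\bf LJ}_v(\pi_v).$$
Thus the local factors interpolate the classical local Jacquet-Langlands transfers.

\end{document}
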